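# Almost sure global well-posedness of the three-dimensional quintic wave equation below $H^{1/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing energy-critical wave equation on $\mathbb T^3$ and on $\mathbb R^3$ is almost surely globally well-posed for randomized data in $H^s\times H^{s-1}$ with $s>4/11$. The previous threshold, due to Oh and Pocovnicu, was $s>1/2$. The main new ingredient is a spacetime $L^q$ estimate, with $q>6$, that is polynomial in the energy. We prove it by applying Serre's determinant inequality to an averaged stress-energy tensor, in an induction on scales.

## 1. Introduction

Let $M=\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ or $M=\mathbb R^3$. We consider real solutions of
$$\Box u=u^5,\qquad \Box=-\partial_t^2+\Delta . \tag{1.1}$$
Write $\mathcal H^s=H^s(M)\times H^{s-1}(M)$ and
$$E[u](t)=\int \tfrac12u_t^2+\tfrac12|\nabla u|^2+\tfrac16u^6\,dx .$$

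We use the randomizations of [OP1, OP2]. For $n\in\mathbb Z^3$, let $f^{(n)}=\hat f(n)e^{in\cdot x}$ on $\mathbb T^3$, and $f^{(n)}=\mathcal F^{-1}(\psi(\cdot-n)\hat f)$ on $\mathbb R^3$. Here $\psi$ is smooth and supported in $[-1,1]^3$, with $\psi(-\xi)=\overline{\psi(\xi)}$ and $\sum_n\psi(\cdot-n)=1$. Set
$$u_j^\omega=\sum_n g_{n,j}(\omega)\,u_j^{(n)},\qquad j=0,1 .$$
The $g_{n,j}$ have mean zero and satisfy $g_{-n,j}=\overline{g_{n,j}}$. Their real and imaginary parts are otherwise independent. They are uniformly subgaussian: $\mathbb E\, e^{\gamma\cdot g_{n,j}}\le e^{c|\gamma|^2}$ for $\gamma\in\mathbb R^2$.

Let $z$ be the free wave with data $(u_0^\omega,u_1^\omega)$. Let $P_\mu$, $\mu=1,2,4,\dots$, be the inhomogeneous Littlewood–Paley projections, and put $z_\mu=P_\mu z$.

### Previous results

Pocovnicu [P] proved almost sure global well-posedness of the energy-critical equation on $\mathbb R^4$ for $s>0$ and on $\mathbb R^5$ for $s\ge0$. Oh and Pocovnicu [OP1] treated $\mathbb R^3$ for $s>1/2$. In [OP2] they proved the same three results on tori.

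For subquintic powers $3<p<5$ on $\mathbb T^3$, Sun and Xia [SX] obtained $s>\frac{p-3}{p-1}$, which tends to $1/2$ as $p\to5$. Bringmann [B] proved almost sure scattering for (1.1) on $\mathbb R^3$ for radial data, with a different, radial randomization.

To my knowledge, $s>1/2$ has remained the best result for (1.1) with general data. It is still the range quoted in [H].

### New results

**Theorem 1.** *Let $M=\mathbb T^3$ or $\mathbb R^3$, let $\frac4{11}<s<1$, and let $(u_0,u_1)\in\mathcal H^s$. Almost surely, (1.1) has a global solution $u=z+w$ with data $(u_0^\omega,u_1^\omega)$ such that*
$$(w,\partial_tw)\in C(\mathbb R;\mathcal H^1),\qquad w\in L^5_{\rm loc}(\mathbb R;L^{10}(M)).$$
*It is unique in this class. If $u^\Lambda$ is the smooth solution with data $P_{\le\Lambda}(u_0^\omega,u_1^\omega)$, then $u^\Lambda-z_{\le\Lambda}\to w$ in these norms on bounded time intervals as $\Lambda\to\infty$.*

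This improves the three-dimensional case of the main theorem of [OP2], and the main theorem of [OP1], with no additional hypothesis. I do not claim that $4/11$ is optimal.

The proof rests on a perturbed version of the following deterministic estimates.

**Theorem 2.** *Let $u$ be a smooth solution of (1.1) on $\mathbb R^{1+3}$ with finite energy $E$. For every unit ball $B\subset\mathbb R^{1+3}$,*
$$\int_B|u|^p\le C_p(1+E)^2\quad(6\le p<8),\qquad \int_B|u|^q\le C_q(1+E)^{9/8}\quad(6\le q<\tfrac{27}4).$$

By comparison, Tao's bound [T] for the global scale-invariant Strichartz norms is $C(1+E)^{CE^{105/2}}$. Theorem 2 concerns local, subcritical norms, but its bounds are polynomial.

No exponent smaller than $9/8$ works for all $q<27/4$. Indeed, take data $(a\phi,0)$, where $\phi\in C_c^\infty$ equals $1$ on $\{|x|\le2\}$ and $a$ is large. In the unit ball the solution is a periodic function of $t$ with amplitude $a$, so $\int_B|u|^q\sim a^q\sim E^{q/6}$.

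### Method and credit

Serre's inequality [S1, S2] applies to positive semidefinite tensors. He points out in [S2] that the stress-energy tensor of the linear wave equation is not positive, and that the inequality fails for it. Our starting point is that, for (1.1), the tensor becomes positive after averaging at unit scale and adding a universal constant.

This uses the virial identity familiar from Morawetz estimates. Induction on scales with Lorentz and affine rescalings is borrowed from Fourier restriction theory (Bourgain, Wolff). The final energy estimate combines a high–low splitting, as in Burq–Tzvetkov [BT2], with an amplitude-dependent version of the integration by parts in [OP1].

A conserved positive tensor for linear waves also appears in recent work on local smoothing; see [LS]. We use no result from that work.

### Notation

Points of $\mathbb R^4$ are $X=(t,x)$, and $\partial$ is the full gradient. The set $B_R(X)$ is the closed Euclidean ball in $\mathbb R^4$, and $B_R=B_R(0)$. A *grid cube* is a closed cube of the lattice $\frac12\mathbb Z^4$; it has diameter $1$.

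Matrix norms are operator norms. Inequalities between symmetric matrices are in the sense of quadratic forms. Eigenvalues are ordered $\lambda_1\ge\dots\ge\lambda_4$.

Fix a smooth radial $\varphi:\mathbb R^4\to[0,1]$, equal to $1$ on $B_{20}$ and supported in $B_{21}$. Put $\rho=\varphi^3$, so that $|\partial^2\rho|\lesssim\rho^{1/3}$.

## 2. Tools

### 2.1. Cauchy theory

On a time interval $I$, write
$$\|v\|_{S}=\|v\|_{L^5_tL^{10}_x},\qquad \|v\|_{\mathcal X}=\|\partial v\|_{L^\infty_tL^2_x}+\|v\|_S+\|v\|_{L^8_{t,x}} .$$
The Strichartz estimate on $\mathbb R^3$ [KT] is
$$\|v\|_{\mathcal X}\lesssim\|\partial v(t_0)\|_{L^2}+\|\Box v\|_{L^1_tL^2_x}.$$
By finite speed of propagation it also holds on $\mathbb T^3$ for bounded $I$, with $\|v(t_0)\|_{L^2}$ added on the right.

We use its standard consequences for the equation
$$\Box v=(v+Z)^5,\qquad Z\in S . \tag{2.1}$$
Finite-energy data give a unique local solution, which continues as long as its $S$ norm is finite. Higher regularity of the data and of $Z$ persists.

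If $v_1,v_2$ solve (2.1) with $Z_1,Z_2$ and the same data, and $\|v_i\|_S+\|Z_i\|_S\le R$, then
$$\|v_1-v_2\|_{\mathcal X}\le C(R)\|Z_1-Z_2\|_S . \tag{2.2}$$
This follows by splitting $I$ into intervals on which the four $S$ norms are small. The same argument gives uniqueness in light cones.

We also use the large-data theorem [BG, T]: a solution of (1.1) on $\mathbb R^3$ with energy at most $K$ is global, and its $\mathcal X(\mathbb R)$ norm is bounded in terms of $K$.

**Lemma 3.** *For every $K$ there are $\eta(K),C(K)>0$ with the following property. If the data on $\mathbb R^3$ at $t_0\in I$ have energy at most $K$, and $\|Z\|_{S(I)}\le\eta(K)$, then (2.1) has a solution on $I$ with $\|v\|_{\mathcal X(I)}\le C(K)$.*

*Proof.* Let $U$ solve (1.1) with the same data. On any subinterval containing $t_0$ on which $\|v\|_S\le\|U\|_{S(\mathbb R)}+2$, estimate (2.2) gives $\|v-U\|_{\mathcal X}\le1$ if $\eta(K)$ is small. The lemma follows by continuity. ∎

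### 2.2. Serre's inequality

We use the following case of [S1, Theorem 2.3]; see also [S2, §2.2]. If $\mathbf A$ is a smooth, compactly supported field of symmetric positive semidefinite $4\times4$ matrices on $\mathbb R^4$, then
$$\int(\det\mathbf A)^{1/3}\lesssim\|\operatorname{Div}\mathbf A\|_{L^1}^{4/3}. \tag{2.3}$$
Here $\operatorname{Div}$ is the row-wise divergence.

**Lemma 4.** *If $\mathbf A$ is as above and $\|\operatorname{Div}\mathbf A\|_{L^1}\le J$ with $J>0$, then*
$$\sum_{Q\ \text{grid cube}}\ \min_Q\,\lambda_1(\mathbf A)\lambda_2(\mathbf A)\lesssim J^2 .$$

*Proof.* Let $f_Q$ be the summand and $F=\sum f_Q$. We may assume $F>0$. Let $X_Q$ be the centre of $Q$, and put
$$h=\frac JF\sum_Q f_Q\,\rho(\cdot-X_Q).$$
Then $\|\operatorname{Div}(\mathbf A+hI)\|_{L^1}\lesssim J$. On $Q$ we have $\det(\mathbf A+hI)\ge f_Qh^2\ge f_Q^3J^2/F^2$. So (2.3) gives $F(J/F)^{2/3}\lesssim J^{4/3}$, which is the claim. ∎

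## 3. The averaged stress-energy tensor

We work with a class of equations that is stable under linear changes of variables.

**Definition.** A *configuration* on a subset of $\mathbb R^4$ consists of a constant symmetric matrix $m$, of signature $(-,+,+,+)$ and with $\|m\|=1$, and smooth real functions $v,Z,W$ such that
$$\operatorname{div}(m\,\partial v)=(v+Z)^5,\qquad |Z|\le1,\qquad |W|\le1+\tfrac1{100}v^6 .$$

The wave equation corresponds to $m_0=\operatorname{diag}(-1,1,1,1)$. The function $W$ is a correction to the potential energy, to be chosen in Section 6. Put
$$Dv=m\,\partial v,\qquad e=|Dv|^2+v^6,$$
$$\mathbf T=Dv\otimes Dv-\big(\tfrac12Dv\cdot\partial v+\tfrac16v^6+W\big)m .$$
Direct differentiation gives
$$\operatorname{Div}\mathbf T=G:=\big((v+Z)^5-v^5\big)Dv-DW . \tag{3.1}$$
The *size* of a configuration on $B_{10}$ and the *distortion* of $m$ are
$$\mathcal E=1+\int_{B_{10}}(e+|G|),\qquad d(m)=\|m^{-1}\|\,|\det m|^{-1/2}\ge1 .$$

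### Rescaling

Let $\Phi$ be an invertible matrix with $\|\Phi\|\le1$. Define $r>0$ by
$$r^{-2}=\|\Phi^{-1}m\Phi^{-\top}\| .$$
Since $\|m\|=1$, we have $r\le1$. The *rescaling by $\Phi$ at $X_0$* is
$$m'=r^2\Phi^{-1}m\Phi^{-\top},\qquad (v',Z',W')(X)=(r^{1/2}v,\ r^{1/2}Z,\ r^3W)(X_0+\Phi X).$$
It is again a configuration, and the suprema of $|v|$ and $|Z|$ do not increase.

At corresponding points, $D'v'=r^{5/2}\Phi^{-1}Dv$ and $G'=r^5\Phi^{-1}G$. With $\delta=|\det\Phi|$, we therefore have
$$\mathcal E'=1+\delta^{-1}\int_{X_0+\Phi B_{10}}\big(r^5|\Phi^{-1}Dv|^2+r^3v^6+r^5|\Phi^{-1}G|\big), \tag{3.2}$$
$$\int_{X_0+\Phi B_1}|v|^p=\delta\, r^{-p/2}\int_{B_1}|v'|^p,\qquad d(m')\le r^{-6}\delta\, d(m). \tag{3.3}$$
The last inequality follows from $\|m'^{-1}\|\le r^{-2}\|m^{-1}\|$ and $|\det m'|=r^8\delta^{-2}|\det m|$.

### Positivity

At points $X$ such that the configuration is defined on $B_{21}(X)$, set
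$$H=\rho*(Dv\otimes Dv),\qquad P=\rho*v^6,\qquad g=\rho*|G|,\qquad \Pi=1+P+g,$$
$$A=\rho*\mathbf T+(C_0+g)I .$$
By (3.1),
$$|\operatorname{Div}A|\le(\rho+|\partial\rho|)*|G| . \tag{3.4}$$

**Lemma 5.** *If the absolute constant $C_0$ is large enough, then*
$$A\ge\tfrac12H+(1+g)I,\qquad A\ge\pm\tfrac3{10}\Pi\, m,\qquad \|A-H\|+|\operatorname{tr}(m^{-1}H)|\lesssim\Pi .$$

*Proof.* Let $h=\operatorname{tr}(m^{-1}H)=\rho*(Dv\cdot\partial v)$. Convolve the identity
$$Dv\cdot\partial v+v(v+Z)^5=\tfrac12\operatorname{div}(m\,\partial (v^2))$$
with $\rho$. Using $|\partial^2\rho|\lesssim\rho^{1/3}$ and Hölder's inequality, we get
$$|h+P|\lesssim\rho^{1/3}*v^2+\rho*(|v|+|v|^5)\lesssim1+P^{5/6}.$$
We have $\rho*\mathbf T=H+bm$, where $b=-h/2-P/6-\rho*W$. Hence
$$|b-P/3|\le P/100+C(1+P^{5/6}).$$
These two bounds give the third claim. They also give an absolute constant $C_1$ such that
$$P\ge C_1\quad\Longrightarrow\quad -h\ge\tfrac9{10}P\ \text{ and }\ \tfrac3{10}P\le b\le\tfrac4{10}P .$$

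If $P\le C_1$, then $b=O(1)$. So $A\ge H+\Pi I$ for large $C_0$, and the first two claims follow.

Suppose $P\ge C_1$. We claim that
$$H+b'm\ge0\qquad\text{for }0\le b'\le-h . \tag{3.5}$$
Since $H\ge0$, it suffices to test on vectors $\xi$ with $\xi^\top m\xi=-1$. Complete $\xi$ to an $m$-orthonormal basis $\xi,\xi_1,\xi_2,\xi_3$. Then $h=-\xi^\top H\xi+\sum_i\xi_i^\top H\xi_i$. Thus $\xi^\top H\xi\ge-h\ge b'$, which proves (3.5).

Taking $b'=2b$ gives $H+bm\ge\frac12H$. Taking $b'=b\mp\frac3{10}P$ gives $H+bm\ge\pm\frac3{10}Pm$. Since $I\ge\pm m$, the first two claims follow. ∎

## 4. A quadratic bound for $p<8$

**Proposition 6.** *Let $6\le p<8$. There is $\eta_p>0$ such that every configuration on $B_{10}$ with $|Z|\le\eta_p$ satisfies*
$$\int_{B_1}|v|^p\lesssim_p d(m)\,\mathcal E^2 .$$

*Proof.* Fix $\eta\le1$ and $V<\infty$. In this proof all configurations satisfy $|Z|\le\eta$ and $|v|\le V$. This class is stable under rescaling.

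Let $\mathcal C$ be the supremum of $\mathcal E^{-2}\int_{B_1}|v|^p$ over those with $m=m_0$. It is finite because $|v|\le V$. Implicit constants below depend only on $p$.

**Step 1.** *For a configuration on $B_{21}(X)$ with $m=m_0$,*
$$\int_{B_1(X)}|v|^p\lesssim\mathcal C\,\lambda_1\lambda_2,\qquad\text{where }\lambda_i=\lambda_i(A(X)). \tag{4.1}$$

Take $X=0$. The form $m_0$ is the identity on a three-dimensional subspace, so Lemma 5 gives $\Pi\lesssim\lambda_2$. It also gives $H\le2A$. Hence $\int_{B_{20}}|\partial v|^2\lesssim\lambda_1$, and
$$H=\xi\otimes\xi+O(\lambda_2)$$
for some vector $\xi$.

After a spatial rotation and a change of sign of $\xi$, we may assume $\xi=(\xi_0,\xi_1,0,0)$ with $\xi_0,\xi_1\ge0$. Since $|\operatorname{tr}(m_0H)|\lesssim\Pi$, we have
$$(\xi_1-\xi_0)^2\le|\xi_1^2-\xi_0^2|\lesssim\lambda_2 .$$

Put $\alpha=t+x_1$, $\beta=t-x_1$, $y=(x_2,x_3)$ and $\partial_\pm=\partial_t\pm\partial_{x_1}$. Test $H$ on $(-1,1,0,0)$ and on the two $y$ directions. Together with $\Pi\lesssim\lambda_2$, this gives
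$$\int_{B_{20}}\big((\partial_+v)^2+|\nabla_yv|^2+v^6+|W|+|G|\big)\lesssim\lambda_2 . \tag{4.2}$$

The corresponding null component of (3.1) is
$$\partial_-\big[(\partial_+v)^2\big]=2\operatorname{div}_y(\partial_+v\,\nabla_yv)-\partial_+\big(|\nabla_yv|^2+\tfrac13v^6+2W\big)-2(G^1-G^0).$$
Here $\partial_+=2\partial_\alpha$ and $\partial_-=2\partial_\beta$. Multiply by a nonnegative cutoff equal to $1$ on $B_{12}$ and supported in $B_{13}$, and integrate over $\{\beta\le\beta_0\}$. By (4.2),
$$\sup_{\beta_0}\int_{B_{12}\cap\{\beta=\beta_0\}}(\partial_+v)^2\,d\alpha\,dy\lesssim\lambda_2 . \tag{4.3}$$

For $\gamma=1,2,4,\dots$, define
$$\Phi_\gamma(\alpha,\beta,y)=(\alpha,\ \gamma^{-2}\beta,\ \gamma^{-1}y).$$
This is $\gamma^{-1}$ times a Lorentz boost. It has $\|\Phi_\gamma\|=1$, $r=\gamma^{-1}$, $\delta=\gamma^{-4}$ and $m'=m_0$.

A *$\gamma$-tile* is the image under $\Phi_\gamma$ of a lattice box of side $\frac12$ in the coordinates $(\alpha,\beta,y)$. Each $\gamma$-tile splits into sixteen $2\gamma$-tiles. A $\gamma$-tile $\tau$ with centre $X_\tau$ lies in $X_\tau+\Phi_\gamma B_1$. For fixed $\gamma$, the sets $\tau^*=X_\tau+\Phi_\gamma B_{10}$ have bounded overlap.

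Start with the $1$-tiles that meet $B_1$. *Select* a $\gamma$-tile $\tau$ if
$$\int_{\tau^*}|\partial v|^2\le\gamma^2\lambda_2 . \tag{4.4}$$
Otherwise split it and examine its sixteen children. All the sets $\tau^*$ that occur lie in $B_{12}$.

By bounded overlap, at most $C\lambda_1/(\gamma^2\lambda_2)$ of the examined $\gamma$-tiles fail (4.4). So the process terminates, and the selected tiles cover $B_1$. Moreover,
$$\#\{\text{selected }\gamma\text{-tiles}\}\lesssim\frac{\lambda_1}{\gamma^2\lambda_2}.$$
For $\gamma\ge2$ this follows by counting parents, and for $\gamma=1$ it follows from $\lambda_1\ge\lambda_2$.

Let $\mathcal E_\tau$ be the size of the rescaling by $\Phi_\gamma$ at $X_\tau$. By (3.2),
$$\mathcal E_\tau\lesssim1+\int_{\tau^*}\Big(\gamma^3(\partial_+v)^2+\gamma\big(|\nabla_yv|^2+v^6+|G|\big)+\gamma^{-1}(\partial_-v)^2\Big).$$
The set $\tau^*$ has width $O(\gamma^{-2})$ in $\beta$. For a selected tile, apply (4.3), (4.2) and (4.4) to the three terms respectively. This gives $\mathcal E_\tau\lesssim\gamma\lambda_2$.

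By (3.3) and the definition of $\mathcal C$,
$$\int_{B_1}|v|^p\lesssim\sum_\gamma\frac{\lambda_1}{\gamma^2\lambda_2}\,\gamma^{p/2-4}\,\mathcal C\,(\gamma\lambda_2)^2\lesssim\mathcal C\lambda_1\lambda_2 ,$$
since $p<8$. This proves (4.1).

**Step 2.** *For a configuration on $B_{10}$ with arbitrary $m$, and any $L\ge10$,*
$$\int_{B_1}|v|^p\lesssim\mathcal C\,L^{p/2-4}\,d(m)\,(\mathcal E+L^3)^2 . \tag{4.5}$$

Diagonalizing $m$ orthogonally, write $m=\Psi m_0\Psi^\top$ with
$$\|\Psi\|=1,\qquad a:=\|\Psi^{-1}\|=\|m^{-1}\|^{1/2},\qquad n:=|\det\Psi|^{-1}=|\det m|^{-1/2}.$$
Thus $d(m)=na^2$. Rescale by $\Phi=\Psi/L$ at $0$. Then $r=1/L$, $m'=m_0$ and $\delta^{-1}=nL^4$. On the new domain $\Phi^{-1}B_{10}$,
$$\int v'^6\le nL\mathcal E,\qquad\int|G'|\le na\mathcal E,\qquad\int|D'v'|\,|\Phi D'v'|\le na\mathcal E . \tag{4.6}$$
This domain contains the $21$-neighbourhood of $\Phi^{-1}B_3$.

Fix a smooth $\chi\ge0$, equal to $1$ on $B_2$ and supported in $B_3$. Put $\mathbf A(X)=\chi(\Phi X)A'(X)$, where primes refer to the rescaled configuration. Then
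$$\operatorname{Div}\mathbf A=\chi(\Phi X)\operatorname{Div}A'+A'\Phi^\top(\partial\chi)(\Phi X).$$
By Lemma 5,
$$\|A'\Phi^\top\|\lesssim\rho*\big(|D'v'|\,|\Phi D'v'|\big)+L^{-1}\Pi' .$$
Using (3.4), (4.6) and $|\Phi^{-1}B_3|\sim nL^4$, we obtain
$$\|\operatorname{Div}\mathbf A\|_{L^1}\lesssim na(\mathcal E+L^3).$$

Let $Q$ be a grid cube that meets $\Phi^{-1}B_1$. Then $\mathbf A=A'$ on $Q$, and $Q\subset B_1(X)$ for every $X\in Q$. Apply (4.1) at a point of $Q$ that minimizes $\lambda_1\lambda_2$, and sum over $Q$ using Lemma 4:
$$\int_{\Phi^{-1}B_1}|v'|^p\lesssim\mathcal C\,n^2a^2(\mathcal E+L^3)^2 .$$
Multiplying by $\delta r^{-p/2}=n^{-1}L^{p/2-4}$ gives (4.5).

**Step 3.** Let $m=m_0$. By (4.5), we can fix $L=L(p)$ so large that
$$\int_{B_1}|v|^p\le\tfrac12\mathcal C\mathcal E^2\qquad\text{whenever }\mathcal E\ge L^3 .$$

Suppose instead that $\mathcal E\le L^3$. Choose $t_0\in[0,1]$ with $\int_{|x|\le5}e(t_0,x)\,dx\le L^3$. Multiply the data at $t_0$ by a cutoff equal to $1$ on $\{|x|\le4\}$ and supported in $\{|x|\le5\}$. The new data have energy $O(L^3)$.

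If $\eta=\eta_p$ is small enough, Lemma 3 applies to these data with the perturbation $Z\mathbf 1_{B_{10}}$. The resulting solution agrees with $v$ on $\{|x|+|t-t_0|<4\}$, which contains $B_1$. Its $L^8$ bound gives $\int_{B_1}|v|^p\le C_p$.

Therefore $\mathcal C\le\max(\frac12\mathcal C,C_p)$. Since $\mathcal C$ is finite, $\mathcal C\le C_p$, independently of $V$. Now (4.5) with $L=10$ proves the proposition for every $m$. ∎

## 5. The bound with exponent $9/8$

**Proposition 7.** *Let $6\le q<27/4$, and define $p\in[6,8)$ by $q=\frac58\cdot6+\frac38p$. Every configuration on $B_{10}$ with $|Z|\le\eta_p$ satisfies*
$$\int_{B_1}|v|^q\lesssim_q d(m)^{3/8}\,\mathcal E^{9/8}.$$

*Proof.* Fix $V<\infty$. Let $\mathcal C$ now be the best constant in this inequality over all configurations, with any $m$, such that $|Z|\le\eta_p$ and $|v|\le V$. It is finite. Let $L\ge10$ be a parameter. Implicit constants depend only on $q$.

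Hölder's inequality and Proposition 6 give $\int_{B_1}|v|^q\lesssim d(m)^{3/8}\mathcal E^{11/8}$. Hence
$$\int_{B_1}|v|^q\lesssim L^{13/4}\,d(m)^{3/8}\mathcal E^{9/8}\qquad\text{if }\mathcal E\le L^{13}. \tag{5.1}$$

Assume from now on that $\mathcal E\ge L^{13}$. Rescale by $L^{-1}I$, which leaves $m$ unchanged. Call the rescaled function $\tilde v$. The symbols $e,G,H,P,g,A$ now refer to the rescaled configuration, while $\mathcal E$ remains the original size. Thus
$$\int_{B_{10L}}e\le L\mathcal E,\qquad\int_{B_{10L}}|G|\le\mathcal E .$$

On $B_{3L}$, put $\tilde A=A+L^{-3}\mathcal E I$ and $\lambda_i=\lambda_i(\tilde A)$. By Lemma 5,
$$L^{-3}\mathcal E\le\lambda_4\le\lambda_1\lesssim L\mathcal E,\qquad\int_{B_{3L}}\lambda_1\lesssim L\mathcal E . \tag{5.2}$$
With $\chi$ as in Section 4, (3.4) and (5.2) give $\|\operatorname{Div}(\chi(\cdot/L)\tilde A)\|_{L^1}\lesssim\mathcal E$. So (2.3) yields
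$$\int_{B_{2L}}(\det\tilde A)^{1/3}\lesssim\mathcal E^{4/3}. \tag{5.3}$$

Fix $X\in B_{2L}$, and evaluate all averaged quantities at $X$. We cover $B_1(X)$ by boxes adapted to $\tilde A$. Let
$$\Phi=(\tilde A/\lambda_1)^{1/2},$$
and let $r,\delta$ be the associated rescaling parameters. Then
$$\|\Phi\|=1,\qquad\Phi^{-1}\tilde A\,\Phi^{-1}=\lambda_1I,\qquad\delta=\lambda_1^{-2}(\det\tilde A)^{1/2}.$$

We have the following four bounds.

- Since $H\le2\tilde A$, we have $\operatorname{tr}(\Phi^{-1}H\Phi^{-1})\lesssim\lambda_1$.
- Since $\tilde A\ge\pm\frac3{10}Pm$, conjugating by $\Phi^{-1}$ gives $r^{-2}P\lesssim\lambda_1$.
- Since $g\le\lambda_4$, we have $\|\Phi^{-1}\|\,g\le(\lambda_1\lambda_4)^{1/2}\le\lambda_1$.
- By (5.2), $r^{-2}\le\|\Phi^{-1}\|^2\lesssim L^4$. Hence $r^5\lambda_1\gtrsim L^{-13}\mathcal E\ge1$.

Consider the boxes $\tau=X+\Phi Q$, with $Q$ a grid cube, that meet $B_1(X)$. They lie in $B_2(X)$ and have volume $\delta/16$, so there are $O(\delta^{-1})$ of them. If $X_\tau$ is the centre of $\tau$, then $\tau\subset X_\tau+\Phi B_1$. The sets $X_\tau+\Phi B_{10}$ lie in $B_{12}(X)$ and have bounded overlap.

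Let $\mathcal E_\tau$ be the size of the rescaling by $\Phi$ at $X_\tau$. By (3.2) and the four bounds,
$$\sum_\tau\mathcal E_\tau\lesssim\delta^{-1}\Big(1+r^5\operatorname{tr}(\Phi^{-1}H\Phi^{-1})+r^3P+r^5\|\Phi^{-1}\|g\Big)\lesssim\delta^{-1}r^5\lambda_1 .$$
Now use (3.3), the definition of $\mathcal C$, and $\sum\mathcal E_\tau^{9/8}\le(\sum\mathcal E_\tau)^{9/8}$:
$$\begin{aligned}\int_{B_1(X)}|\tilde v|^q&\lesssim\mathcal C\,\delta r^{-q/2}\big(r^{-6}\delta\,d(m)\big)^{3/8}\big(\delta^{-1}r^5\lambda_1\big)^{9/8}\\&=\mathcal C\,d(m)^{3/8}\,r^{27/8-q/2}\,\delta^{1/4}\lambda_1^{9/8}\\&\le\mathcal C\,d(m)^{3/8}\,\lambda_1^{5/8}(\det\tilde A)^{1/8}.\end{aligned}$$
The last step uses $r\le1$ and $q<27/4$.

Integrate over $X\in B_{2L}$. By Hölder's inequality, (5.2) and (5.3),
$$\int_{B_L}|\tilde v|^q\lesssim\mathcal C\,d(m)^{3/8}(L\mathcal E)^{5/8}(\mathcal E^{4/3})^{3/8}.$$
Undoing the first rescaling multiplies the integral by $L^{q/2-4}$. Therefore
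$$\int_{B_1}|v|^q\lesssim L^{q/2-27/8}\,\mathcal C\,d(m)^{3/8}\mathcal E^{9/8}.$$

The power of $L$ is negative. Fixing $L=L(q)$ large and recalling (5.1), we get $\mathcal C\le\max(\frac12\mathcal C,C_q)$. Hence $\mathcal C\le C_q$, independently of $V$. ∎

**Proof of Theorem 2.** After a translation, apply Propositions 6 and 7 with $m=m_0$, $v=u$ and $Z=W=0$. Then $G=0$, $d(m_0)=1$ and $\mathcal E\lesssim1+E$. ∎

## 6. The energy estimate

**Proposition 8.** *Let $\frac4{11}<\sigma<1$ and $R_0\ge1$. There is $N_0=N_0(\sigma,R_0)$ such that the following holds for dyadic $N\ge N_0$. Let $Z=\sum_{\mu>N}Z_\mu$ be a finite dyadic sum of smooth functions supported in $B_{R_0}$, with*
$$|Z_\mu|\le\mu^{-\sigma},\qquad|\partial Z_\mu|\le\mu^{1-\sigma}.$$
*Let $v$ solve (2.1) on $\mathbb R^3$, with $C_c^\infty$ data at $t=0$ of energy at most $E_N:=N^{2-2\sigma}$. Then $v$ is global, and*
$$\sup_tE[v](t)\le3E_N,\qquad\|v\|_{S(\mathbb R)}\le C(\sigma,R_0,N).$$

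The point is that these bounds do not depend on the number of terms in $Z$.

*Proof.* Implicit constants depend only on $\sigma$ and $R_0$.

**A continuous family of solutions.** For $\vartheta\in[0,1]$, let $v_\vartheta$ solve (2.1) with $\vartheta Z$ in place of $Z$, and with the given data. The function $u=v_\vartheta+\vartheta Z$ solves $\Box u=u^5+\vartheta\Box Z$. Hence
$$\Big|\frac d{dt}E[u]\Big|\lesssim\|\Box Z(t)\|_{L^2}E[u]^{1/2}.$$
So $E[v_\vartheta]$ is bounded by a constant that depends on $Z$ and the data, but not on $t$ or $\vartheta$.

Applying Lemma 3 on finitely many intervals shows that $v_\vartheta$ is global and smooth, with $S$ norm bounded uniformly in $\vartheta$. By (2.2), the map $\vartheta\mapsto v_\vartheta$ is continuous into $\mathcal X(\mathbb R)$.

**The correction $W$.** Fix $0<\varepsilon<(22\sigma-8)/19$ and put $q=\frac{27}4-\varepsilon>6$. Fix a smooth $\theta:\mathbb R\to[0,1]$, vanishing on $[-1,1]$ and equal to $1$ outside $[-2,2]$. Define
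$$\kappa_\mu=\big(\mu E_N^{1/16}\big)^{8/19},\qquad F_\mu(y)=y^5\theta(y/\kappa_\mu),\qquad W=\vartheta\sum_\mu Z_\mu F_\mu(v_\vartheta).$$
Since $E_N\le\mu^2$, we have $1\le\kappa_\mu\le\mu$.

We have $|Z|\lesssim N^{-\sigma}$ and $|W|\lesssim N^{-\sigma}|v_\vartheta|^5$. So for large $N$, the quadruple $(m_0,v_\vartheta,\vartheta Z,W)$ is a configuration to which Proposition 7 applies.

Write $v=v_\vartheta$. By (3.1),
$$G=\vartheta\sum_\mu\Big[Z_\mu\big(5v^4-F_\mu'(v)\big)Dv-F_\mu(v)\,DZ_\mu\Big]+O\big(Z^2(1+|v|^3)|\partial v|\big).$$
Thus $G$ is supported in $B_{R_0}$, and
$$|G|\lesssim\sum_{\mu>N}\Big[\mu^{-\sigma}v^4|\partial v|\,\mathbf 1_{|v|\le2\kappa_\mu}+\mu^{1-\sigma}|v|^5\,\mathbf 1_{|v|\ge\kappa_\mu}\Big]+N^{-2\sigma}(1+e). \tag{6.1}$$

Let $Y(\vartheta)=\int_{\mathbb R^4}|G|$. Then $Y(0)=0$. The function $Y$ is continuous, because $(v_\vartheta,\partial v_\vartheta)$ depends continuously on $\vartheta$ in $L^8(B_{R_0})\times L^2(B_{R_0})$.

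**The bootstrap.** We show that, for large $N$,
$$Y(\vartheta)\le E_N\quad\Longrightarrow\quad\sup_tE[v_\vartheta]\le3E_N\ \text{ and }\ Y(\vartheta)\le\tfrac12E_N . \tag{6.2}$$

Assume $Y(\vartheta)\le E_N$. We have $\int\mathbf T^{00}dx=E[v]+\int W\,dx$. By (3.1), this quantity varies in time by at most $Y(\vartheta)$. Also $\int|W|\,dx\lesssim N^{-\sigma}(1+E[v])$. Hence $\sup_tE[v]\le3E_N$ for large $N$.

Every translate of the configuration therefore has size $O(E_N)$. Covering $B_{R_0}$ by unit balls and applying Proposition 7, we get
$$\int_{B_{R_0}}|v|^q\lesssim E_N^{9/8}.$$
By the Cauchy–Schwarz and Chebyshev inequalities,
$$\int_{B_{R_0}}v^4|\partial v|\,\mathbf 1_{|v|\le2\kappa_\mu}\lesssim E_N^{1/2}\big(\kappa_\mu^{8-q}E_N^{9/8}\big)^{1/2}\le\mu^\varepsilon\kappa_\mu^{5/8}E_N^{17/16},$$
$$\int_{B_{R_0}}|v|^5\,\mathbf 1_{|v|\ge\kappa_\mu}\lesssim\kappa_\mu^{5-q}E_N^{9/8}\le\mu^\varepsilon\kappa_\mu^{-7/4}E_N^{9/8}.$$
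The choice of $\kappa_\mu$ balances the two contributions to (6.1):
$$\mu^{-\sigma}\kappa_\mu^{5/8}E_N^{17/16}=\mu^{1-\sigma}\kappa_\mu^{-7/4}E_N^{9/8}=\mu^{5/19-\sigma}E_N^{41/38}.$$
Our choice of $\varepsilon$ implies $\frac5{19}-\sigma+\varepsilon<0$, so the sum over $\mu>N$ converges. Since $E_N^{3/38}=N^{3(1-\sigma)/19}$, we conclude that
$$Y(\vartheta)\lesssim E_N\Big(N^{\frac{8-22\sigma}{19}+\varepsilon}+N^{-2\sigma}\Big).$$
Both exponents are negative, so (6.2) holds for large $N$.

By continuity, $Y(1)\le E_N$, and the energy bound follows. Finally, $|Z|\le\mathbf 1_{B_{R_0}}$. So $\mathbb R$ splits into at most $C(\sigma,R_0,N)$ intervals on which $\|Z\|_S\le\eta(3E_N)$. Applying Lemma 3 on each gives the $S$ bound. ∎

## 7. Proof of Theorem 1

Fix $\frac4{11}<\sigma<\sigma'<s$. Randomness enters only through the following standard lemma.

**Lemma 9.** *Almost surely, $(u_0^\omega,u_1^\omega)\in\mathcal H^s$ and, for every $T<\infty$,*
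$$\sup_\mu\ \mu^{\sigma'}\Big(\|z_\mu\|_{L^\infty([-T,T]\times M)}+\mu^{-1}\|\partial z_\mu\|_{L^\infty([-T,T]\times M)}\Big)<\infty, \tag{7.1}$$
$$\sum_\mu\|z_\mu\|_{S([-T,T])}<\infty . \tag{7.2}$$

*Proof.* The first assertion follows by taking the expectation of the squared norm.

For $2\le r<\infty$, the subgaussian Khintchine inequality [BT1, Lemma 3.1] gives
$$\Big\|\sum_n g_{n,j}c_n\Big\|_{L^r_\omega}\lesssim_r\|c\|_{\ell^2}.$$
We also have $\|f^{(n)}\|_{L^r}\lesssim\|f^{(n)}\|_{L^2}$, uniformly in $n$. With Minkowski's inequality, these yield
$$\mathbb E\,\|\partial^kz_\mu\|_{L^r([-T-1,T+1]\times M)}\lesssim_{r,T}\mu^{k-s}\|(u_0,u_1)\|_{\mathcal H^s},\qquad k=0,1,2 .$$
Taking $r=10$ and $k=0$ proves (7.2).

For $r>4$, Sobolev embedding on spacetime balls of radius $1/\mu$ gives
$$\|f\|_{L^\infty([-T,T]\times M)}\lesssim\mu^{4/r}\big(\|f\|_{L^r}+\mu^{-1}\|\partial f\|_{L^r}\big),$$
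with the norms on the right taken over $[-T-1,T+1]\times M$. Apply this to $z_\mu$ and $\partial z_\mu$, with $4/r<s-\sigma'$. The sum over $\mu$ of the quantities in (7.1) then has finite expectation. It suffices to consider integer $T$. ∎

Fix $\omega$ as in Lemma 9, and fix $T\ge1$. Constants may now depend on $\omega$ and $T$. The solutions $u^\Lambda$ are smooth and global by the deterministic theory. The function $w^\Lambda=u^\Lambda-z_{\le\Lambda}$ has zero data and solves
$$\Box w^\Lambda=(w^\Lambda+z_{\le\Lambda})^5 .$$
We claim that
$$\sup_\Lambda\|w^\Lambda\|_{S([-T,T])}<\infty . \tag{7.3}$$

**Bounded regions.** If $M=\mathbb T^3$, regard all functions as periodic functions on $\mathbb R^3$. Given $R\ge1$, let
$$\mathcal K=\{|x|+|t|\le R+T\},\qquad R_0=R+T+1 .$$
Choose a smooth $\zeta$, equal to $1$ near $\mathcal K$ and supported in $B_{R_0}$.

For $\Lambda>N$, let $v$ solve (2.1) with $Z=\sum_{N<\mu\le\Lambda}\zeta z_\mu$, and with the Cauchy data of $\zeta z_{\le N}$ at $t=0$. By (7.1),
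$$|\zeta z_\mu|\lesssim\mu^{-\sigma'},\qquad|\partial(\zeta z_\mu)|\lesssim\mu^{1-\sigma'} .$$
Summing over $\mu\le N$ gives $E[v](0)\lesssim N^{2-2\sigma'}$. Since $\sigma'>\sigma$, we can fix $N$, independently of $\Lambda$, so large that all hypotheses of Proposition 8 hold. Thus $\|v\|_S$ is bounded uniformly in $\Lambda$.

In $\mathcal K$, the functions $v$ and $w^\Lambda+z_{\le N}$ solve the same equation with the same data, so they coincide. Hence $w^\Lambda$ is bounded in $L^5_tL^{10}_x([-T,T]\times\{|x|\le R\})$, uniformly in $\Lambda$. On $\mathbb T^3$, taking $R=10$ proves (7.3).

**The exterior region in $\mathbb R^3$.** By (7.2), choose $R$ so large that
$$\sum_\mu\|\mathbf 1_{|x|>R-T}\,z_\mu\|_{S([-T,T])}\le\eta(1).$$
Apply Lemma 3 with zero data and $Z=\mathbf 1_{|x|>R-T}\,z_{\le\Lambda}$. The resulting solution has $S$ norm at most $C(1)$. By uniqueness in cones, it equals $w^\Lambda$ on $[-T,T]\times\{|x|>R\}$. Together with the bound on $\{|x|\le R\}$, this proves (7.3) on $\mathbb R^3$.

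**Conclusion.** By (7.2), $z_{\le\Lambda}\to z$ in $S([-T,T])$. By (7.3) and (2.2), the sequence $w^\Lambda$ is Cauchy in $\mathcal X([-T,T])$. Integrating $\partial_tw^\Lambda$ in time shows that it is also Cauchy in $C_tL^2_x$.

The limit $w$ satisfies $(w,\partial_tw)\in C([-T,T];\mathcal H^1)$ and $w\in S([-T,T])$. The nonlinearities converge in $L^1_tL^2_x$, so $\Box w=(w+z)^5$, with zero data. Uniqueness follows from (2.2) with $Z_1=Z_2=z$. Since $T$ was arbitrary, Theorem 1 is proved. ∎
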